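\documentclass[10pt,twocolumn,prl,amsfonts,floatfix]{revtex4}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[normalem]{ulem}

\newcommand{\ps}{p_{\sigma}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Thouless law for the momentum band density of periodic networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a periodic quantum graph with rationally independent edge lengths,
the probability that a momentum lies in the spectrum depends only on
the combinatorial graph. We prove that it is at most $Ce^{-R/C}$,
where $R$ is the classical electrical resistance across the
fundamental cell. We also prove that the momentum-averaged Landauer
conductance of an open network is at most $CR^{-1}e^{-R/C}$. The
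constant depends only on the maximal degree and on a radius within
which every vertex sees a cycle or a pendant edge. It is independent
of the size and shape of the network. This establishes Thouless's
localization law for such networks. In particular, the decay length in
a lattice wire is at most linear in its cross-section.
\end{abstract}

\maketitle

By Floquet--Bloch theory, the width of a spectral band of a periodic
medium records how strongly an eigenvalue of the fundamental cell
responds to a twist of the boundary conditions. Edwards and Thouless
\cite{ET} took this response as a measure of how well the cell
conducts. Thouless \cite{Th} then predicted that a coherent wire,
however thick, becomes exponentially insulating once its classical
resistance exceeds a constant multiple of $\hbar/e^{2}$. The
prediction underlies the scaling theory of localization \cite{AALR}
and is well understood at a physical level of rigor \cite{Dor,Bee}.
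On quantum graphs \cite{BK,KS97} it can be posed without any ensemble
of disorder. Band and Berkolaiko \cite{BB} showed that the density
$\ps$ of the momentum bands is the same for all rationally independent
edge lengths, and asked whether this number is related to other graph
invariants.

In this Letter we relate it to electrical resistance, in the way
Thouless predicted. Take, for example, a strip of width $W\geq2$ cut
from the square lattice, with generic edge lengths that repeat after
$L$ columns. One period has resistance $L/W$, and we obtain
$\ps\leq Ce^{-L/(CW)}$ with an absolute constant $C$. The gaps
therefore take up almost all momenta as soon as the aspect ratio of
the cell is large, regardless of the width.

We now give the precise setting. On a connected metric graph we solve
$-\psi''=k^{2}\psi$ with Kirchhoff conditions: at each vertex $\psi$
is continuous and its outgoing derivatives add up to zero. Our only
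structural assumption is local.

\smallskip\noindent
(H) \emph{All degrees are at most $\Delta$, and the subgraph induced
by each ball of combinatorial radius $\rho$ contains a cycle or a
pendant edge.}
\smallskip

\noindent
A pendant edge is one with an endpoint of degree one. Loops and double
edges count as cycles. Every $\Z^{d}$-periodic graph other than a
subdivided line satisfies (H) for some $\Delta$ and $\rho$, and these
numbers do not change when the cell is enlarged. Throughout, $C$ and
$c$ are positive constants that depend only on $\Delta$ and $\rho$ and
may change from line to line.

Consider first a $\Z^{d}$-periodic graph with momentum spectrum
$\sigma$ and finite quotient graph $\Gamma$. The quotient inherits
(H). The band density is
\begin{equation}
\ps=\lim_{K\to\infty}\frac{1}{K}\big|\sigma\cap[0,K]\big|.
\end{equation}
Regard every edge as a unit resistor. The resistance between two sets
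of vertices of $\Gamma$ is given by
\begin{equation}
\frac{1}{R(V_{0},V_{1})}=
\min_{\phi|_{V_{0}}=0,\ \phi|_{V_{1}}=1}\ \sum_{e}(\nabla_{e}\phi)^{2},
\label{eq:R}
\end{equation}
where $\nabla_{e}\phi$ is the difference of the values of $\phi$ at
the ends of $e$. We put $R(V_{0},V_{1})=0$ if the sets meet. Call a
set of vertices of $\Gamma$ a \emph{wall} if deleting all its lifts
breaks the periodic graph into finite pieces. The resistance $R$ of
the cell is the largest resistance between two walls. For $d=1$ there
is also the usual resistance per period $R_{1}$. Its inverse is the
least value, per cell, of the sum in \eqref{eq:R} among functions that
grow by one over a period.

\smallskip\noindent
\textbf{Theorem 1.} \emph{If a periodic graph satisfies (H) and the
edge lengths of its cell are rationally independent, then}
\begin{equation}
\ps\leq Ce^{-R/C}.\label{eq:thm1}
\end{equation}
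\emph{For $d=1$ the same bound holds with $R_{1}$ in place of $R$.}
\smallskip

Consider next a finite graph with infinite leads attached to some of
its vertices. The leads count towards the degrees and are split into
two nonempty groups, left and right. If $t(k)$ is the matrix of
transmission amplitudes from left to right, the Landauer conductance
is $g(k)=\tr t^{*}t$. Now $R$ denotes the resistance between the far
ends of the left leads and those of the right leads, each lead being
one more unit resistor.

\smallskip\noindent
\textbf{Theorem 2.} \emph{If a finite graph with leads satisfies (H)
and its edge lengths are rationally independent, then}
\begin{equation}
\lim_{K\to\infty}\frac{1}{K}\int_{0}^{K}g(k)\,dk
\leq\frac{C}{R}\,e^{-R/C}.\label{eq:thm2}
\end{equation}

The main step is Ohm's law, that is, the bound $C/R$ in
\eqref{eq:thm2}. We cut the graph into small tiles, each of which is a
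perfect mirror at one special value of its phases. Near that value,
replacing the tile by a reservoir can hardly lower the mean
conductance. We replace the tiles one after another, the best mirrors
first, until only a classical network remains. Exponential decay then
follows by putting pieces of large resistance in series.

\paragraph*{\uline{Torus averages and scattering matrices.}}

The momentum enters the problem only through the phases
$\kappa_{e}=kl_{e}$ modulo $2\pi$, which equidistribute on a torus
when the lengths $l_{e}$ are rationally independent. This is the
approach of Barra and Gaspard \cite{BG}. We write $\av{\cdot}$ and
$\Pr$ for the average and the probability over independent uniform
phases. By \cite{BB},
\begin{equation}
\ps=\Pr\big(\text{there is a nonzero Bloch solution}\big),
\label{eq:BB}
\end{equation}
where the quasi-momentum may take any real value.

On a lead we write $\psi=a^{\rm in}e^{-ikx}+a^{\rm out}e^{ikx}$. The
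scattering matrix $S\colon a^{\rm in}\mapsto a^{\rm out}$ is unitary
and symmetric \cite{BK,KS00}. The equations for the amplitudes on the
edges have a determinant that is a polynomial in the variables
$e^{i\kappa_{e}}$ with constant term one. Outside its zero set, which
is closed and of measure zero, the incoming waves determine the
solution and $S$ is continuous. Since $g$ is bounded, the limit in
\eqref{eq:thm2} exists and equals $\av{g}$. We discard such null sets
from now on. Likewise, $1-zK$ is invertible for all but finitely many
$z$, whatever the matrix $K$.

We denote the operator norm by $\|\cdot\|$ and the $\ell^{p}$ norm of
the singular values by $\|\cdot\|_{p}$, so that $g=\|t\|_{2}^{2}$. For
a matrix, $\re H=(H+H^{*})/2$.

\paragraph*{\uline{The comb.}}

Take a line with $N$ pendant edges per period, attached at distinct
points, so that $R_{1}=N$. If $t$ is the transmission amplitude of one
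period, a Bloch solution exists exactly when $|\re(1/t)|\leq1$. The
phase of the edge between consecutive periods makes $\arg t$ uniform
and independent of $|t|$. Hence
$\ps=\frac{2}{\pi}\av{\arcsin|t|}$, which for $N=1$ is the value
$0.64$ found in \cite{BB}. The straight path through the cell gives
$t$ a Fourier coefficient equal to $(2/3)^{N}$. Therefore
\begin{equation}
\ps\geq\tfrac{2}{\pi}\av{|t|}\geq\tfrac{2}{\pi}\,(2/3)^{R_{1}},
\label{eq:comb}
\end{equation}
and no bound that decays faster than exponentially can replace
\eqref{eq:thm1}. Without the pendant edges we would still have
$R_{1}=N$, but $\ps=1$. Some hypothesis like (H) is thus necessary.

A pendant edge with phase $\pi/2$ forces $\psi$ to vanish at its base,
which then reflects every wave. We now find such mirrors in all graphs
that satisfy (H).

\paragraph*{\uline{Tiles and mirrors.}}

In the finite graph (the quotient, in the periodic case) choose a
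maximal set of centers at mutual distances greater than $2\rho$.
Assign each vertex to its nearest center, breaking ties by a fixed
order of the centers. Each resulting class is connected, contains the
$\rho$-ball around its center and lies in the $2\rho$-ball. If the
class contains a pendant edge, equip it with a spanning tree, which
necessarily includes that edge. Otherwise equip it with a spanning
tree and one more edge, so that it has exactly one cycle. We call
these subgraphs \emph{tiles}. All other edges, and the leads, are
\emph{links}. An end of a link attached to a tile is a \emph{port} of
that tile. The numbers of edges and ports of a tile are bounded by
$C$, so there are at most $C$ types of tile.

Let $\kappa_{B}$ be the vector of phases on the edges of a tile $B$,
and let $\Theta(\kappa_{B})$ be its scattering matrix when its ports
are regarded as leads. Define $\kappa_{B}^{*}$ by giving the phase
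$\pi/2$ to one pendant edge in the first case, the phase $\pi$ to one
edge of the cycle in the second case, and the phase $0$ to all other
edges. We claim that
\begin{equation}
\|\Theta(\kappa_{B})+1\|\leq C\,|\kappa_{B}-\kappa_{B}^{*}|,
\label{eq:mirror}
\end{equation}
where $|\cdot|$ is the maximum distance on the torus.

Indeed, $\psi$ has equal values at the ends of an edge of phase $0$
and opposite values at the ends of an edge of phase $\pi$. At
$\kappa_{B}^{*}$ it therefore vanishes at all vertices of $B$, except
possibly the tip of the special pendant edge. Hence
$a^{\rm out}=-a^{\rm in}$. Suppose in addition that $a^{\rm in}=0$.
Apply the Kirchhoff condition successively, moving towards the special
pendant edge or towards the cycle. It shows that $\psi'=0$ on all
edges off the cycle. Along the cycle $\psi'$ returns with the opposite
sign, so it vanishes there too. Thus the square linear system that
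determines $\Theta$ is nonsingular at $\kappa_{B}^{*}$, and $\Theta$
is smooth nearby. Since $\|\Theta+1\|\leq2$ everywhere,
\eqref{eq:mirror} follows.

We write the phase of each finite link as a sum of two independent
uniform phases, one for each of its ports. A port on a lead also
receives a uniform phase, which has no effect on the singular values
of $t$. A tile, together with its halves of the links, then has the
scattering matrix
\begin{equation}
U=D\,\Theta D,\label{eq:U}
\end{equation}
where $D$ is diagonal with independent entries uniform on the unit
circle. The matrices of different tiles are independent.

\paragraph*{\uline{Inserting one tile.}}

Let $S$ be symmetric and unitary, and give each of its channels $x$ a
real potential $\phi_{x}$. Define the energy
\begin{equation}
\En(S)=\frac{1}{2}\sum_{x,y}|S_{xy}|^{2}(\phi_{x}-\phi_{y})^{2}.
\label{eq:energy}
\end{equation}
Suppose that a set $B$ of $n$ channels has a common potential.
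Attaching the scatterer $U$ to these channels turns
\[
S=\begin{pmatrix}S_{0}&\tau\\ \tau^{T}&r\end{pmatrix}
\quad\text{into}\quad
S'=S_{0}+\tau U(1-rU)^{-1}\tau^{T},
\]
where $r$ is the block of $B$. The matrix $S'$ is again symmetric and
unitary. Put
\begin{equation}
s_{B}=\sum_{x}\sum_{y\in B}|S_{xy}|^{2}(\phi_{x}-\phi_{y})^{2}.
\label{eq:share}
\end{equation}

\smallskip\noindent
\textbf{Lemma 1.} \emph{Let $\Theta$ be symmetric and unitary, let
$\delta=\|\Theta+1\|$, and let $U$ be as in \eqref{eq:U}. Then the
average over $D$ satisfies}
\begin{equation}
\av{\En(S')}\leq\En(S)+C_{n}\,\delta^{1/(36n)}\,s_{B},
\label{eq:lemma1}
\end{equation}
\emph{with $C_{n}$ depending only on $n$.}
\smallskip

The bound is uniform in $S$, which will describe the rest of the
network and may have arbitrarily narrow resonances.

To prove it, shift the potentials so that they vanish on $B$. Let
$\Phi$ be the diagonal matrix of the remaining ones, and write
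$s=s_{B}=\|\Phi\tau\|_{2}^{2}$. By unitarity,
$\En(S')=\tr\Phi^{2}-\tr(\Phi S'\Phi S'^{*})$, and $\En(S)$ is the
same expression with $S_{0}$ in place of $S'$. Put
\[
K=rU,\qquad Y_{m}=UK^{m},\qquad X_{m}=\tau Y_{m}\tau^{T}.
\]
The matrices $Y_{m}$ and $X_{m}$ are symmetric contractions. Unitarity
gives $\tau^{T}\bar{\tau}=1-KK^{*}$, so the sum
$\sum_{m}K^{m}\tau^{T}\bar{\tau}K^{*m}$ telescopes and is at most $1$.
Hence $\sum_{m}\|X_{m}\|_{2}^{2}$ is finite and
$\sum_{m}\|\Phi X_{m}\|_{2}^{2}\leq s$.

For $|z|=1$ the substitution $U\to zU$ preserves the law of $U$ and
turns $S'$ into $S_{0}+\sum_{m\geq0}z^{m+1}X_{m}$. Parseval's identity
in $z$ gives
\begin{equation}
\av{\En(S')}=\En(S)-\Big\langle\sum_{m\geq0}f_{m}\Big\rangle,
\label{eq:parseval}
\end{equation}
where the numbers $f_{m}=\tr(\Phi X_{m}\Phi X_{m}^{*})$ are real. By
symmetry $\|X_{m}\Phi\|_{2}=\|\Phi X_{m}\|_{2}$, so
\begin{equation}
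\sum_{m}|f_{m}|\leq s.\label{eq:crude}
\end{equation}
It is therefore enough to treat small $\delta$.

With the Hermitian matrix $A=\tau^{*}\Phi\tau$ define
$Q(Y,Y')=\tr(AYA^{T}Y'^{*})$. Then $f_{m}=Q(Y_{m},Y_{m})$ and
\begin{equation}
|Q(Y,Y')|\leq s\,\|Y\|\,\|Y'\|.\label{eq:Qbound}
\end{equation}
The form $Q$ is indefinite. However, a symmetric matrix of rank one
can be written as $vv^{T}$, and
\begin{equation}
Q(vv^{T},vv^{T})=(v^{*}Av)^{2}\geq0.\label{eq:positive}
\end{equation}
This is the essential use of time-reversal symmetry. We fix small
numbers $\eta$ and $\gamma$, put $\theta=1-\eta$, and split
$\sum f_{m}$ into the short-time part $\sum\theta^{m}f_{m}$ and the
long-time part $\sum(1-\theta^{m})f_{m}$. Each part reduces to
\eqref{eq:positive}, for a different reason.

\emph{Short times.} First replace $U$ by the perfect mirror
$U_{0}=-D^{2}$, whose diagonal entries $w_{1},\dots,w_{n}$ are
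independent and uniform. Let
$N=U_{0}(1-\sqrt{\theta}\,rU_{0})^{-1}$, and let $N_{j}$ be $N$ with
$w_{j+1},\dots,w_{n}$ set to zero. Thus $N_{0}=0$ and $N_{n}=N$. The
increment $N_{j}-N_{j-1}$ is symmetric, and it has rank at most one by
the resolvent identity. It depends only on $w_{1},\dots,w_{j}$, and by
analyticity its average over $w_{j}$ is zero. The cross terms in
$\av{Q(N,N)}$ therefore vanish, and \eqref{eq:positive} gives
$\av{Q(N,N)}\geq0$. By Parseval's identity this says that
$\av{\sum\theta^{m}f_{m}}\geq0$ for $U_{0}$. Letting $\theta\to1$
proves the lemma for $\delta=0$.

In general $\|U-U_{0}\|=\delta$, so returning to $U$ changes $Y_{m}$
by at most $(m+1)\delta$ in norm. By \eqref{eq:Qbound} it changes
$f_{m}$ by at most $2(m+1)\delta s$. Hence
\begin{equation}
\Big\langle\sum_{m}\theta^{m}f_{m}\Big\rangle\geq-2\delta\eta^{-2}s.
\label{eq:short}
\end{equation}

\emph{Long times.} Call $K$ \emph{degenerate} if it has two
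eigenvalues, counted with algebraic multiplicity, of modulus at least
$1-2\gamma$ and at distance less than $\gamma$ from each other.
Suppose that $K$ is not degenerate. Then each eigenvalue $\lambda$
with $|\lambda|\geq1-\gamma$ is simple and lies at distance at least
$\gamma$ from the other $n-1$ eigenvalues $\mu$. Its spectral
projection $P_{\lambda}=\prod_{\mu}(K-\mu)/(\lambda-\mu)$ has norm at
most $(2/\gamma)^{n-1}$. As $P_{\lambda}$ is a polynomial in $K$, the
rank one matrix $UP_{\lambda}$ is symmetric. Write
\begin{equation}
Y_{m}=\sum_{|\lambda|\geq1-\gamma}\lambda^{m}\,UP_{\lambda}+Z_{m}.
\label{eq:modes}
\end{equation}
On the range of $1-\sum P_{\lambda}$, the contraction $K$ is
triangular in some orthonormal basis. Its diagonal part has norm at
most $1-\gamma$ and its strictly triangular part has norm at most $2$.
There $\|K^{m}\|\leq\sum_{j<n}\binom{m}{j}2^{j}(1-\gamma)^{m-j}$,
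which gives $\sum_{m}m\|Z_{m}\|\leq C_{n}\gamma^{-2n}$.

Insert \eqref{eq:modes} into $\sum(1-\theta^{m})Q(Y_{m},Y_{m})$. By
\eqref{eq:crude} we may sum in the sense of Abel. There are three
kinds of terms. Those that contain $Z_{m}$ contribute at most
$C_{n}\eta\gamma^{-3n}s$ in absolute value, by \eqref{eq:Qbound} and
$1-\theta^{m}\leq\eta m$. Those with the same eigenvalue in both
arguments are nonnegative by \eqref{eq:positive}. For distinct
$\lambda$ and $\mu$, the quantity $Q(UP_{\lambda},UP_{\mu})$ is
multiplied by
\[
\sum_{m}(1-\theta^{m})\zeta^{m}
=\frac{\eta\zeta}{(1-\zeta)(1-\theta\zeta)},
\qquad\zeta=\lambda\bar{\mu}.
\]
This factor has modulus at most $2\eta/\gamma^{2}$, because
$2|1-\theta\zeta|\geq|1-\zeta|\geq|\lambda-\mu|\geq\gamma$. Altogether,
for nondegenerate $K$,
\begin{equation}
\sum_{m}(1-\theta^{m})f_{m}\geq-C_{n}\eta\gamma^{-3n}s.
\label{eq:long}
\end{equation}

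\emph{Degeneracy is rare.} This is a version of Minami's estimate
\cite{Min}. Let $\lambda$ and $\mu$ be the two close eigenvalues of a
degenerate $K$. There are orthonormal vectors with
$Ke_{1}=\lambda e_{1}$ and $Ke_{2}=\mu e_{2}+\beta e_{1}$, and
$|\beta|^{2}\leq1-|\mu|^{2}\leq4\gamma$. On their span,
$K-\lambda/|\lambda|$ has norm at most $5\sqrt{\gamma}$. Put
$\varepsilon=5\sqrt{\gamma}+\delta<1$ and, for $|z|=1$,
\[
K_{z}=(1-\varepsilon)z\,rU_{0},\qquad
H_{z}=\re\big[2(1-K_{z})^{-1}-1\big].
\]
If $y=(1-K_{z})x$, then
$y^{*}H_{z}y=\|x\|^{2}-\|K_{z}x\|^{2}\geq\varepsilon\|x\|^{2}$. In
particular $H_{z}\geq0$. If $z$ is within $\varepsilon$ of
$\bar{\lambda}/|\lambda|$ and $x$ lies in the span of $e_{1}$ and
$e_{2}$, then $\|y\|\leq3\varepsilon\|x\|$. So $H_{z}$ has two
eigenvalues at least $1/(9\varepsilon)$ on a fraction at least
$\varepsilon/\pi$ of the unit circle.

Consider the quadratic form $q(H)=(\tr H)^{2}-\tr H^{2}$. It equals
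$\sum_{i\neq j}h_{i}h_{j}$ in terms of the eigenvalues of $H$. For
fixed $z$, switch on $w_{1},\dots,w_{n}$ one at a time, as above. Then
$H_{z}$ starts from the identity, and each increment has conditional
mean zero and is the real part of a matrix of rank at most one. Such
an increment has at most one positive and at most one negative
eigenvalue, so $q$ is nonpositive on it. Hence
$\av{q(H_{z})}\leq q(1)\leq n^{2}$. Averaging over $z$ gives
$(\varepsilon/\pi)(9\varepsilon)^{-2}\Pr(K\text{ degenerate})\leq n^{2}$,
that is,
\begin{equation}
\Pr(K\text{ degenerate})\leq C_{n}(\sqrt{\gamma}+\delta).
\label{eq:minami}
\end{equation}

For degenerate $K$ we bound the long-time part by \eqref{eq:crude}.
Combining \eqref{eq:short}, \eqref{eq:long} and \eqref{eq:minami},
\[
\Big\langle\sum_{m}f_{m}\Big\rangle\geq
-C_{n}\big(\delta\eta^{-2}+\eta\gamma^{-3n}+\sqrt{\gamma}\big)s.
\]
The choice $\eta=\delta^{1/3}$, $\gamma=\delta^{1/(18n)}$ and
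\eqref{eq:parseval} complete the proof of Lemma 1.

\paragraph*{\uline{Ohm's law.}}

Let $\Omega$ be any collection of tiles together with the links
between them. It need not be connected. Regard the other links
attached to it as leads, split into left and right. Give each tile a
real potential $\phi$, and give the far ends of the left and right
leads the potentials $0$ and $1$. We prove that
\begin{equation}
\av{g}\leq C_{0}\sum_{\text{links }e}(\nabla_{e}\phi)^{2},
\label{eq:ohm}
\end{equation}
where the sum includes the leads and $C_{0}$ depends only on $\Delta$
and $\rho$.

For a set $O$ of tiles, let $S_{O}$ be the scattering matrix of the
network from which these tiles, with their halves of the links, have
been removed. It has one channel for each lead of $\Omega$ and one for
each port of a removed tile. Each channel carries the potential of the
far end or the tile to which it points. If nothing is removed, then
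$\En(S_{O})=g$. If every tile is removed, each link transmits
perfectly between two channels, and $\En(S_{O})$ is the sum in
\eqref{eq:ohm}.

To interpolate, label a tile $B$ that has $E_{B}$ edges by
$u_{B}=(|\kappa_{B}-\kappa_{B}^{*}|/\pi)^{E_{B}}$. The labels are
independent and uniform on $[0,1]$. Put
\[
O(u)=\{B:u_{B}<u\},\qquad F(u)=\av{\En(S_{O(u)})}.
\]
Let $\bar{s}_{B}(u)$ be the average of \eqref{eq:share} for the matrix
$S_{O(u)\cup\{B\}}$. This matrix is independent of all phases of $B$.
Therefore
\begin{equation}
u\sum_{B}\bar{s}_{B}(u)=\Big\langle\sum_{B\in O(u)}s_{B}\Big\rangle
\leq2F(u).\label{eq:shares}
\end{equation}

Now raise the threshold from $u$ to $u+h$ for one tile at a time. The
step for $B$ matters only when $u\leq u_{B}<u+h$, which has
probability $h$. In that event \eqref{eq:mirror} and Lemma 1 show that
removing $B$ lowers the energy, averaged over the port phases of $B$,
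by at most $C(u+h)^{c}s_{B}$. The average of $s_{B}$ at this step is
$\bar{s}_{B}(u)+O(h)$, since for a fixed network all quantities are
bounded and the other thresholds have moved by at most $h$. For the
same reason $F$ is Lipschitz. Letting $h\to0$ and using
\eqref{eq:shares}, we get, for almost every $u$,
\begin{equation}
F'(u)\geq-Cu^{c}\sum_{B}\bar{s}_{B}(u)\geq-2Cu^{c-1}F(u).
\end{equation}
As $u^{c-1}$ is integrable, $F(0)\leq e^{2C/c}F(1)$. This is
\eqref{eq:ohm}.

The minimum of the sum in \eqref{eq:ohm} is $1/R'$, where $R'$ is the
resistance of $\Omega$ with every tile short-circuited. In the setting
of Theorem 2, with $\Omega$ the whole graph,
\begin{equation}
R'\geq cR.\label{eq:compare}
\end{equation}
To see this, take the minimizer for $R$ and give each tile the value
at one of its vertices. The new difference across a link is a sum of
at most $C$ old differences, taken along the link and the adjacent
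tiles. Each old difference is used at most $C$ times, so
\eqref{eq:compare} follows from the Cauchy--Schwarz inequality. We
conclude that $\av{g}\leq C/R$.

\paragraph*{\uline{Networks in series.}}

Joining two networks along many links creates resonances between them.
We need a bound on their effect that is independent of the number of
links. The following lemma is a matrix form of Kolmogorov's weak-type
inequality. Estimates of this kind are known \cite{Ran,AENSS}, and we
include the short proof.

\smallskip\noindent
\textbf{Lemma 2.} \emph{Let $M=a(1-zK)^{-1}b$, where $a$, $b$ and $K$
are fixed matrices, $\|K\|\leq1$, and $z$ is uniform on the unit
circle. Let $\nu(\lambda)$ be the number of singular values of $M$
that are at least $\lambda>0$. Then}
\begin{align}
\av{\nu(\lambda)}&\leq8\|a\|_{2}\|b\|_{2}/\lambda,\label{eq:weak}\\
\big\langle\|M\|_{4/3}^{1/2}\big\rangle
&\leq12\,\|a\|_{2}^{1/2}\|b\|_{2}^{1/2},\label{eq:43}\\
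\big\langle\|M\|_{1}^{1/2}\big\rangle
&\leq12\,\|a\|_{4/3}^{1/2}\|b\|_{4/3}^{1/2}.\label{eq:trace}
\end{align}

Rescale so that $\|a\|_{2}^{2}=\|b\|_{2}^{2}=\omega$. Let
$T=(a^{*}\ \ b)$ and $H=T^{*}(1-zK)^{-1}T$. Then $M$ is a block of $H$,
and $\re H\geq0$ in the unit disk. The rational function
$P(z)=H(\lambda+H)^{-1}$ satisfies $P^{*}P\leq\re P$, as one sees by
testing on $(\lambda+H)x$. It is thus bounded in the disk, and the
mean value property gives
$\av{\|P\|_{2}^{2}}\leq\tr P(0)\leq2\omega/\lambda$. On some subspace
of dimension $\nu(\lambda)$ we have $\|Hx\|\geq\lambda\|x\|$, and so
$\|(\lambda+H)x\|\leq2\|Hx\|$. Hence $P$ has at least $\nu(\lambda)$
singular values not less than $1/2$. This proves \eqref{eq:weak}.

If $\|M\|_{4/3}\geq\lambda$, the singular values $m_{i}$ of $M$ obey
$\sum_{i}\min(1,(m_{i}/\lambda)^{4/3})\geq1$. Therefore
\[
\Pr(\|M\|_{4/3}\geq\lambda)\leq
\frac{4}{3\lambda^{4/3}}\int_{0}^{\lambda}\!x^{1/3}\av{\nu(x)}dx
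\leq\frac{32\omega}{\lambda}.
\]
Integration gives \eqref{eq:43}, since $2\sqrt{32}<12$. For
\eqref{eq:trace}, use the singular value decomposition to write
$a=a_{1}a_{2}$ with $\|a_{1}\|_{4}\|a_{2}\|_{2}=\|a\|_{4/3}$, and
similarly $b=b_{2}b_{1}$. By H\"older's inequality,
$\|M\|_{1}\leq\|a_{1}\|_{4}\|a_{2}(1-zK)^{-1}b_{2}\|_{2}\|b_{1}\|_{4}$.
Apply \eqref{eq:43} and $\|\cdot\|_{2}\leq\|\cdot\|_{4/3}$ to the
middle factor. This proves Lemma 2.

Return to a collection of tiles $\Omega$ with resistance $R'$, each of
whose components has a lead. With the tiles short-circuited, let $h$
be the potential that carries a unit current, equal to $0$ on the left
and $R'$ on the right. The links that cross a generic level of $h$
carry currents $|\nabla_{e}h|$ in the same direction, and these add up
to one. Hence $|\nabla_{e}h|\leq1$. If $h_{I}$ is $h$ truncated to an
interval $I\subset[0,R']$, integration over the levels also gives
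\begin{equation}
\sum_{e}(\nabla_{e}h_{I})^{2}\leq
\sum_{e}|\nabla_{e}h|\,|\nabla_{e}h_{I}|=|I|.\label{eq:levels}
\end{equation}

Fix $\ell=\max(2,(12e)^{4}C_{0})$, put $J=\lfloor R'/\ell\rfloor$, and
suppose that $J\geq4$. Divide $[0,R']$ into $J$ equal intervals and
group the tiles into $J$ slabs according to the value of $h$. Links
join only equal or consecutive slabs. The left leads are attached to
the first slab and the right leads to the last. Any run of consecutive
slabs is itself a network with left and right leads. Using $h_{I}$,
rescaled to $[0,1]$, in \eqref{eq:ohm}, we find that its transmission
matrix satisfies
\begin{equation}
\av{\|t\|_{2}^{2}}\leq C_{0}/\ell\leq(12e)^{-4}.\label{eq:slab}
\end{equation}
In particular $\langle\|t\|_{2}^{1/2}\rangle\leq e^{-1}/12$ for a
single slab.

Two adjacent runs have independent scattering matrices. Their union
has the transmission matrix $t=t''(1-r'r'')^{-1}t'$, where $r'$ and
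$r''$ are the reflection matrices that face each other. Shifting the
phases of all left ports of the second run by $\vartheta$ preserves
its law. It multiplies $t''$ by $e^{i\vartheta}$ and $r''$ by
$z=e^{2i\vartheta}$. So Lemma 2 applies with $a=t''$ and $b=t'$.
Adding one slab at a time and using \eqref{eq:43}, we obtain for a run
of $j\geq2$ slabs
\begin{equation}
\big\langle\|t\|_{2}^{1/2}\big\rangle\leq
\big\langle\|t\|_{4/3}^{1/2}\big\rangle\leq e^{-j}/12.\label{eq:run}
\end{equation}
Now split $\Omega$ into two runs of at least two slabs each. By
\eqref{eq:trace}, the transmission matrix of $\Omega$ satisfies
\begin{equation}
\big\langle\|t\|_{1}^{1/2}\big\rangle\leq e^{-J}/12.\label{eq:decay}
\end{equation}

Since $\|t\|\leq1$, we have $g=\int_{0}^{1}2x\,\nu(x)\,dx$. For the
same splitting, \eqref{eq:weak} then gives
$\av{g}\leq16\av{\|t'\|_{2}}\av{\|t''\|_{2}}$. If the first run has
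$j$ slabs, H\"older's inequality with \eqref{eq:slab} and
\eqref{eq:run} yields
\[
\av{\|t'\|_{2}}\leq\big\langle\|t'\|_{2}^{1/2}\big\rangle^{2/3}
\big\langle\|t'\|_{2}^{2}\big\rangle^{1/3}\leq e^{-2j/3},
\]
and similarly for $t''$. Thus $\av{g}\leq16e^{-2J/3}$. By
\eqref{eq:compare} this gives \eqref{eq:thm2} for large $R$. For
bounded $R$, \eqref{eq:thm2} is Ohm's law. Theorem 2 is proved.

\paragraph*{\uline{Density of the bands.}}

A quasi-momentum acts as a magnetic flux through $\Gamma$ and breaks
the symmetry used in \eqref{eq:positive}. We avoid it by working on
two subgraphs that carry no flux.

Let $V_{0}$ and $V_{1}$ be walls at resistance $R$. We may assume that
$R$ is large, as otherwise \eqref{eq:thm1} is trivial. Let
$\Omega_{i}$ consist of the tiles that meet $V_{i}$, and let $\Omega$
consist of the remaining tiles. Resistance is at most distance, so
$\Omega_{0}$ and $\Omega_{1}$ are disjoint and no link joins them.
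Regard the links from $\Omega$ to $\Omega_{0}$ as left leads and those
to $\Omega_{1}$ as right leads. The proof of \eqref{eq:compare}
applies if, in each tile of $\Omega_{i}$, we take the value at a
vertex of $V_{i}$. Hence \eqref{eq:decay} holds with $J\geq cR$.

Let $r_{0}$, $r_{1}$ and $t$ be the reflection and transmission
matrices of $\Omega$, let $S_{i}$ be the scattering matrix of
$\Omega_{i}$, and put $G_{i}=(1-S_{i}r_{i})^{-1}S_{i}$. All these
matrices are taken without flux. Using the singular value
decomposition separately on each component of $\Omega$, write $t=ab$
with $\|a\|_{2}^{2}=\|b\|_{2}^{2}=\|t\|_{1}$.

Suppose that $\psi$ is a Bloch solution. The subgraph
$\Omega\cup\Omega_{0}$ avoids the wall $V_{1}$, so its cycles lift to
closed cycles. Each of its components therefore lifts isomorphically
to the periodic graph. Restricting $\psi$ to such lifts gives a
flux-free solution $\psi_{0}$ on $\Omega\cup\Omega_{0}$. In the same
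way we get $\psi_{1}$ on $\Omega\cup\Omega_{1}$. The two lifts of a
component of $\Omega$ differ by a period. So
$\psi_{1}=\Lambda\psi_{0}$ on $\Omega$, where $\Lambda$ multiplies by
a constant of modulus one on each component. It commutes with $a$ and
$b$.

Let $x$ be the amplitudes of $\psi_{0}$ entering $\Omega$ from the
left, and $y$ the amplitudes of $\psi_{1}$ entering from the right.
Then $x=S_{0}(r_{0}x+t^{T}\Lambda^{-1}y)$ and
$y=S_{1}(r_{1}y+t\Lambda x)$, or equivalently
\begin{equation}
x=G_{0}b^{T}\Lambda^{-1}(a^{T}y),\qquad y=G_{1}a\Lambda(bx).
\label{eq:bloch}
\end{equation}
Assume that
\begin{equation}
\|bG_{0}b^{T}\|<1\quad\text{and}\quad\|a^{T}G_{1}a\|<1.\label{eq:gap}
\end{equation}
Multiplying the equations in \eqref{eq:bloch} by $b$ and $a^{T}$ shows
that $bx=0$ and $a^{T}y=0$, and so $x=y=0$. No wave then enters
$\Omega$, and the solution vanishes there. Consequently no wave enters
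$\Omega_{0}$ or $\Omega_{1}$, and $\psi=0$.

Condition \eqref{eq:gap} does not involve the quasi-momentum, so it
excludes all Bloch solutions at once. The matrix $S_{i}$ is
independent of $\Omega$, and its law is invariant under
$S_{i}\to zS_{i}$. Given the phases of $\Omega$, \eqref{eq:weak} with
$\lambda=1$ shows that each inequality in \eqref{eq:gap} fails with
probability at most $8\|t\|_{1}$. From \eqref{eq:BB} and
\eqref{eq:decay},
\begin{equation}
\ps\leq\av{\min(1,16\|t\|_{1})}\leq
4\big\langle\|t\|_{1}^{1/2}\big\rangle\leq e^{-J},
\end{equation}
which is \eqref{eq:thm1}.

Finally let $d=1$ and $R_{1}>2$. Let $h$ be the harmonic function on
the periodic graph that grows by $R_{1}$ over a period. It carries a
unit current, so again $|\nabla_{e}h|\leq1$. The vertices where $h$ is
within $1/2$ of $0$ modulo $R_{1}$ therefore form a wall, and so do
those where it is within $1/2$ of $R_{1}/2$. Interpolating between
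them linearly in $h$ and using \eqref{eq:levels} gives
$R\geq(R_{1}-2)/4$. This completes the proof of Theorem 1.

\paragraph*{\uline{Conclusions.}}

The band density of \cite{BB} is bounded by an exponential of the
classical resistance, and by \eqref{eq:comb} the exponent cannot in
general be improved beyond a constant factor. Standard resistance
estimates \cite{LP} give three consequences. First, a wire with $L$
disjoint cross-sections of at most $W$ edges each has resistance at
least $L/W$. Its mean conductance, and the band density of its
periodic repetition, decay on a length at most $CW$. Secondly, a cube
of side $L$ in the lattice $\Z^{d}$, $d\geq2$, with leads on opposite
faces has $\av{g}\leq CL^{d-2}$. The conductivity is thus finite in
every such dimension. Thirdly, on the square lattice the mean
transmission from one lead to leads at distance $L$ decays at least as
a power of $L$, because the resistance grows like $\log L$.

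These bounds should be compared with what is known for random
operators. For the Anderson model on a strip of width $W$, the
smallest Lyapunov exponent is conjectured to be at least of order
$1/W$ \cite{BGV}, while Bourgain's lower bound \cite{Bou} is
$\exp(-CW\log^{4}W)$. The correct localization scale has been reached
for band and block random matrices \cite{Dro,Yin}, following Schenker
\cite{Sch}. Those models have of order $W^{2}$ random parameters in
each cross-section, whereas a lattice wire has only of order $W$. Pure
point spectrum has recently been announced for the planar Anderson
model with uniform disorder \cite{OAI}. For quantum graphs,
localization has been obtained on a chain \cite{SS} and, with random
edge lengths, near spectral edges \cite{KP}.

Several ingredients of our argument are borrowed. Replacing part of a
conductor by a reservoir is B\"uttiker's model of dephasing
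\cite{But}. Averaging by analyticity goes back to \cite{Llo,MPS}. The
sign in \eqref{eq:positive} is that of weak localization \cite{Bee}.
The derivative of $F$ is computed as in Russo's formula \cite{Gri},
and the composition of slabs follows the fractional moment method
\cite{AM,AENSS}. An edge phase is a perturbation of rank two, for
which $Q$ has no sign. The mirror tiles, Lemma 1 and the ordering of
the tiles by their labels are what overcome this.

Our results are upper bounds on momentum averages, and the constants
are far from optimal. We do not know whether $C$ can be taken absolute
for all graphs without vertices of degree two. That would require a
substitute for the mirrors on graphs of large girth or large degree. A
lower bound on $\ps$ that matches \eqref{eq:thm1} for thick wires is
also not addressed here.

\end{document}
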